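\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{Short intervals, Euler products and the converse theorem for $\GL(3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the converse theorem for $\GL(3)$ over $\F_q(t)$, with $q$ odd and large, is false if one twists only by characters unramified outside $\infty$. The counterexamples are tempered, have pure algebraic Satake parameters, and violate the Riemann hypothesis. They are built from a prime number theorem for short intervals, which we prove for fixed $q$.
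\end{abstract}

\maketitle

\section{Introduction}

\subsection{Twists and converse theorems}

Since Hecke and Weil, automorphic forms have been recognized by the functional equations of their twisted $L$-functions. Let $K$ be a global field, and let $\Pi$ be an irreducible admissible representation of $\GL_n(\A_K)$ with automorphic central character, whose Euler product converges in a half-plane. The twist of $\Pi$ by a cuspidal representation $\tau$ is called \emph{nice} if $L(s,\Pi\times\tau)$ and $L(s,\widetilde\Pi\times\widetilde\tau)$ are entire, are bounded in vertical strips, and satisfy
\begin{align}\label{nice}
L(s,\Pi\times\tau)=\epsilon(s,\Pi\times\tau)\,L(1-s,\widetilde\Pi\times\widetilde\tau).
\end{align}
We call $\Pi$ \emph{quasi-automorphic} if it agrees with an automorphic representation at almost all places.

For $n\ge3$, there are two classical ways to economize on twists. The first lowers their \emph{rank}: $\Pi$ is automorphic once all twists of rank at most $n-2$ are nice. This is due to Jacquet--Piatetski-Shapiro--Shalika \cite{JPSS} for $n=3$, and to Cogdell--Piatetski-Shapiro \cite{CPS99} in general. The second confines their \emph{ramification}. Let $S$ be a non-empty finite set of places, containing the archimedean ones, with $S$-class number one. By \cite[Thm.~3]{CPS94}, $\Pi$ is quasi-automorphic once all twists of rank at most $n-1$ that are unramified outside $S$ are nice; see also Booker--Krishnamurthy \cite{BK}.

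Can both savings be made at once? The first case of this problem reads:
\begin{quote}
\emph{Is a representation of $\GL_3(\A_K)$ quasi-automorphic if its twists by all characters unramified outside $S$ are nice?}
\end{quote}
For $K=\Q$ and $S=\{\infty\}$, this asks whether a cubic Euler product with a single functional equation is automorphic. A positive answer is predicted, for tempered $\Pi$, by the automorphy conjecture for the Selberg class (see \cite{Pe}), and it is the working hypothesis of the computations of Farmer--Koutsoliotas--Lemurell \cite{FKL}.

The results in rank two all point towards a positive answer. Conrey--Farmer \cite{CF} treated small levels over $\Q$. Booker--Lee--Zubrilina \cite{BLZ} proved that there are finitely many solutions of each level, weight and growth rate. Dimitrov obtained modularity when the coefficients are integers (see \cite[Sect.~1]{BLZ}). Li--Zhang \cite{LZ} showed that unramified twists suffice over every number field with infinitely many units.

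In this article we give a negative answer in rank three, for $K=\F_q(t)$ and $S=\{\infty\}$. The characters in question are then those which detect short intervals, and our arithmetic input is the following estimate. Here $\Lambda$ is the von Mangoldt function of $\F_q[t]$.

\begin{thm}\label{PNT}
There is an absolute constant $C$ with the following property. Let $q$ be a power of an odd prime $p$, let $1\le h<n$, and let $f_0\in\F_q[t]$ be monic of degree $n$. Then
\begin{align}
\Big|\sum_{\deg(f-f_0)<h}\Lambda(f)\,-\,q^h\Big|\ \le\ C^n\,q^{(h+h/p+3)/2}.
\end{align}
\end{thm}

The exponent of $q$, and the geometry behind it, are due to Sawin \cite{Sa21}, who built on Hast--Matei \cite{HM}. His estimate for $\Lambda$ has a factor $n^{O(n)}$ in place of $C^n$, so it requires $q$ to grow with $n$. Our addition is a bound for Betti numbers which allows $q$ to stay fixed. For progressions to squarefree moduli, Sawin \cite{Sa24} obtained such bounds by a different method.

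\subsection{Main results}

From now on $K=\F_q(t)$, $p$ is the characteristic, and $\zeta=e^{2\pi i/p}$. The letter $P$ denotes a monic irreducible polynomial, and $|f|:=q^{\deg f}$.

\begin{thm}\label{main}
There is an absolute constant $q_0$ such that, for every odd prime power $q\ge q_0$, there are uncountably many irreducible admissible representations $\Pi$ of $\GL_3(\A_K)$ with trivial central character and the following properties.
\begin{enumerate}
\item[(a)] Every $\Pi_P$ is unramified and tempered. Moreover, its Satake parameters $\alpha_{P,i}$ are algebraic, all their conjugates have absolute value $1$, and $\prod_{i=1}^3(1-|P|^5\alpha_{P,i}T)\in\Z[\zeta][T]$.
\item[(b)] The twist of $\Pi$ by every idele class character unramified outside $\infty$ is nice.
\item[(c)] The function $L(s,\Pi)$ has a zero with $\re s>1/2$.
\item[(d)] The representation $\Pi$ is not quasi-automorphic.
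\end{enumerate}
\end{thm}

Since $\F_q[t]$ has class number one, the rank $n-1$ in \cite[Thm.~3]{CPS94} cannot be lowered when $n=3$. This remains so under the Ramanujan conjecture, and even when the Euler factors are pure and integral as in (a). The counterexamples propagate to higher rank.

\begin{cor}\label{maincor}
Let $q\ge q_0$ be odd and $n\ge3$. There is an everywhere tempered representation of $\GL_n(\A_K)$, with automorphic central character, which satisfies \emph{(b)}, \emph{(c)} and \emph{(d)}.
\end{cor}

\begin{remark}
We prove nothing over $\Q$. The same construction would need primes in all intervals $[x,x+x^{1/8}]$, which is far beyond what the Riemann hypothesis gives.
\end{remark}

\begin{remark}
Euler products with prescribed zeros and poles have been built before by adjusting their values at primes, in the work of Seip \cite{Se} and Bochkov--Romanov \cite{BR} on Helson zeta functions. No functional equation is imposed there.
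\end{remark}

\subsection{A road map for Theorem \ref{main}}

\subsubsection{Equations and unknowns}
Write $L(s,\Pi)=\sum a(f)|f|^{-s}$. The functional equations in (b) prescribe the sums of $a(f)$ over about $q^{2j/3}$ intervals in degree $j$, in terms of coefficients of lower degree. There are about $q^j/j$ new unknowns $a(P)$ in that degree. Counts of this kind guide \cite{BLZ} and Booker--Sutherland \cite{BS}. By Thm.~\ref{PNT}, every interval contains primes, so the system can be solved one degree at a time. This is done in Sect.~\ref{construct}.

\subsubsection{Extra equations and two norms}
The difficulty is to keep $a(P)$ bounded. Estimating the dual sums by absolute values loses a factor $q^{j/6}$ when they are as long as the original sums. We therefore impose \emph{more} equations than (b) requires, about $q^{5j/6}$ in degree $j$, chosen so that the long dual sums vanish. The short ones are controlled by the mean square of $a(P)$, which decays by a power. The mean square and the maximum are bounded together by induction in Sect.~\ref{bounds}.

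\subsubsection{The M\"obius function as a Gauss sum}
Thm.~\ref{PNT} is proved in Sect.~\ref{geometry}. The usual bounds for Betti numbers lose $n^{O(n)}$ because $\mu(g)$ is a character of the discriminant of $g$, a polynomial of large degree. We replace that character by the Gauss sum of the Bezoutian of $g$ and $g'$, whose phase has degree four. The proofs of Thm.~\ref{main} and Cor.~\ref{maincor} are completed in Sects.~\ref{finish}--\ref{corsec}.

\section{Preliminaries}

Let $\M_j$ be the set of monic polynomials of degree $j$. For $m\ge0$, put
\[
U:=1+t^{-1}\F_q[[t^{-1}]],\qquad G_m:=U/(1+t^{-m-1}\F_q[[t^{-1}]]).
\]
Then $G_m$ has order $q^m$. A monic $f$ defines an element $f^*:=t^{-\deg f}f$ of $U$. For $m\le j$ and $x\in G_m$, the \emph{interval}
\[
I_j(x):=\{f\in\M_j: f^*\in x\}
\]
has the form $\{f:\deg(f-f_0)<j-m\}$. We write $N_j(x)$ for the number of primes in it.

For a continuous character $\chi$ of $U$, put $\chi(f):=\chi(f^*)$, and let $c(\chi)$ be the least $m$ with $\chi\in\widehat G_m$. The values of $\chi$ are $p$-power roots of unity. The idele class characters unramified outside $\infty$ are exactly the characters $\omega_\chi|\cdot|^z$ with $z\in\mathbb C$, where $\omega_\chi$ takes the value $\chi(P)$ on a uniformizer at $P$. By orthogonality and the Cauchy--Schwarz inequality, any complex numbers $a(f)$ satisfy
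\begin{align}\label{LS}
\sum_{\chi\in\widehat G_m}\Big|\sum_{f\in\M_i}a(f)\chi(f)\Big|^2\ \le\ \max(q^m,q^i)\sum_{f\in\M_i}|a(f)|^2 .
\end{align}

\begin{lemma}\label{cubic}
If $|b|<1$, then $1-bT+\overline bT^2-T^3=\prod_{i=1}^3(1-\alpha_iT)$ with $|\alpha_i|=1$ and $\alpha_1\alpha_2\alpha_3=1$.
\end{lemma}

\begin{proof}
At $z=e^{i\phi}$, the polynomial $z^3-bz^2+\overline bz-1$ equals $2ie^{3i\phi/2}\big(\sin(3\phi/2)-\operatorname{Im}(be^{i\phi/2})\big)$. The bracket has alternating signs at $\phi=\pi/3,\pi,5\pi/3,7\pi/3$, which gives three roots on the unit circle.
\end{proof}

The next lemma uses the device of fixing the derivative, as in Poonen \cite{Po} and Sawin--Shusterman \cite{SS}.

\begin{lemma}\label{gcd}
Let $I\subset\M_j$ be an interval with $q^h$ elements, where $h\ge j/8$. The number of $f\in I$ with $\deg\gcd(f,f')>j/84$ is $O_q(q^{h-j/(100p)})$.
\end{lemma}

\begin{proof}
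Partition $I$ according to the value of $f'$. Each class has the form $\{f_1+s^p:\deg s<h/p\}$. The class with $f'=0$, if there is one, has at most $q^{h/3+1}$ elements, which is acceptable.

In any other class, $g=\gcd(f,f')$ is one of the $O_{q,\varepsilon}(q^{\varepsilon j})$ monic divisors of $f_1'$. Fix $g$ of degree greater than $j/84$. If $g$ divides both $f_1+s_1^p$ and $f_1+s_2^p$, then $g\mid(s_1-s_2)^p$, so that $s_1=s_2$ or $\deg(s_1-s_2)>j/(84p)$. Hence $g$ divides a proportion at most $q^{-j/(84p)}$ of the class. Summing over $g$ gives the lemma.
\end{proof}

\begin{lemma}\label{primes}
Let $q$ be odd and larger than an absolute constant, and let $j$ be large in terms of $q$. For $1\le m\le7j/8$ and $x\in G_m$, we have
\[
\frac{q^{j-m}}{2j}\ \le\ N_j(x)\ \le\ \frac{2q^{j-m}}{j}.
\]
\end{lemma}

\begin{proof}
Put $h=j-m\ge j/8$. The error in Thm.~\ref{PNT} is at most $q^{h+3/2}(Cq^{-1/24})^j$, which is $o(q^h)$ if $q>C^{24}$. A proper prime power $f$ has $\deg\gcd(f,f')\ge j/2$, so these contribute $o(q^h)$ by Lem.~\ref{gcd}.
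\end{proof}

We also need two results of Katz. Cohomology is taken over $\overline\F_q$, with coefficients in $\overline\Q_\ell$ for a prime $\ell\ne p$.

\begin{lemma}[{\cite[Appendix]{Ho}; see also \cite[Sect.~3]{GL}}]\label{HK}
Let $V\subset\PP^N$ be a complete intersection of dimension $d$, whose singular locus has dimension at most $\delta$. For $r\ge d+\delta+2$, the restriction $H^r(\PP^N)\to H^r(V)$ is surjective.
\end{lemma}

\begin{lemma}[{\cite[Thm.~12]{Ka}}]\label{Betti}
There is an absolute constant $C_1$ with the following property. Let $Z\subset\A^N$ be defined over $\F_q$ by $R$ equations of degree at most $4$. Let $Q$ be a polynomial of degree at most $4$, and let $\mathcal L_{\psi(Q)}$ be an associated Artin--Schreier sheaf. Then $\sum_r\dim H^r_c(Z,\mathcal L_{\psi(Q)})\le C_1^{N+R}$.
\end{lemma}

\section{The construction: solving degree by degree}\label{construct}

In Sects.~\ref{construct}, \ref{bounds} and \ref{finish}, $q$ is odd and larger than an absolute constant, and $J$ is an integer prime to $p$ which is large in terms of $q$. Implied constants may depend on $q$ unless we say otherwise. They never depend on $J$.

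\subsection{Step 1: The component at infinity}

We borrow $\Pi_\infty$ from a genuine cusp form. Choose $\gamma\in\F_{q^3}\setminus\F_q$ with $\Tr_{\F_{q^3}/\F_q}\gamma=0$. For a monic $g\in\F_{q^3}[t]$ with roots $a_l$, put
\[
\Theta(g):=\zeta^{\Tr(\gamma\sum_la_l^J)},
\]
where $\Tr$ is the trace from $\F_{q^3}$ to $\F_p$. By Newton's identities, $\Theta$ is a character of the analogue of $G_J$ over $\F_{q^3}$, and
\[
\Theta(1+yt^{-J})=\zeta^{-\Tr(J\gamma y)}.
\]
We view $\Theta$ as a Hecke character of $\F_{q^3}(t)$. It is not Galois invariant because $\gamma\notin\F_q$. It is trivial on $\A_K^\times$ because $\gamma$ has trace zero. Its automorphic induction $\pi$ to $\GL_3(\A_K)$ (see \cite{JPSS,La}) is therefore cuspidal, unramified outside $\infty$, and of trivial central character.

Let $\chi$ be a character of $U$, let $\mathrm N$ be the norm from $\F_{q^3}(t)$ to $K$, and put
\begin{align}
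\kappa=\kappa(\chi):=\max(J,c(\chi)),\qquad D=D(\chi):=3\kappa-3.
\end{align}
We claim that $c(\Theta\cdot\chi\circ\mathrm N)=\kappa$. For $c(\chi)>J$, this follows from the surjectivity of the trace. For $c(\chi)\le J$, we have $\chi(\mathrm N(1+yt^{-J}))=\zeta^{\Tr(\beta y)}$ with some $\beta\in\F_q$, and $\beta\ne J\gamma$.

It follows that $L(s,\pi_\infty\otimes\omega_{\chi,\infty})=1$, and that
\[
L(s,\pi\otimes\omega_\chi)=\sum_g\Theta(g)\chi(\mathrm Ng)\,q^{-3s\deg g}
\]
is a polynomial of degree $D$ in $q^{-s}$. Comparing leading coefficients in its functional equation, we get
\begin{align}\label{W}
\epsilon(s,\pi\otimes\omega_\chi)=W_\chi\,q^{-Ds},\qquad
W_\chi=\sum_{\deg g=\kappa-1}\Theta(g)\chi(\mathrm Ng),\qquad |W_\chi|=q^{D/2}.
\end{align}

\subsection{Step 2: The equations}

Given complex numbers $b_P$, define a multiplicative function $a$ and sums $S_j$ by
\begin{align}\label{Euler}
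\sum_{e\ge0}a(P^e)T^e:=\frac1{1-b_PT+\overline{b_P}T^2-T^3},\qquad
S_j(\chi):=\sum_{f\in\M_j}a(f)\chi(f).
\end{align}
Thus $a(P)=b_P$. For $j>J$, put $m_j:=\lfloor5j/6\rfloor$ and
\begin{align}\label{R}
R_j(\chi):=\begin{cases}
W_\chi\,q^{j-D}\,\overline{S_{D-j}(\chi)}&\text{if }D/2<j\le D,\\
0&\text{otherwise.}
\end{cases}
\end{align}
This depends only on the $b_P$ with $\deg P<j$. The system we shall solve is
\begin{align}\label{system}
S_j(\chi)=R_j(\chi)\qquad\text{for all }j>J\text{ and }\chi\in\widehat G_{m_j}.
\end{align}
It includes equations with $j<D/2$, which the functional equation does not ask for. They serve the following purpose.

\begin{lemma}\label{short}
Suppose that \eqref{system} holds in all degrees less than $j$, and that $R_j(\chi)\ne0$. Then $i:=D-j$ satisfies
\[
\kappa=\frac{i+j}3+1,\qquad 0\le i\le\frac{6\kappa}5,\qquad i\le\frac{2j}3+2,\qquad\kappa\le\frac{5j}9+2 .
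\]
\end{lemma}

\begin{proof}
The first relation is the definition of $D$, and $0\le i<D/2<j$ by \eqref{R}. If $i>6\kappa/5$, then $i>J$ and $c(\chi)\le m_i$. Then \eqref{system} gives $S_i(\chi)=R_i(\chi)=0$, so $R_j(\chi)=0$, a contradiction. The last two relations follow from the first two.
\end{proof}

\subsection{Step 3: The recursion}

We begin with
\begin{align}\label{start}
b_P:=0\quad(\deg P<J),\qquad b_P:=q^{-\lceil J/4\rceil}\quad(\deg P=J).
\end{align}
Let $j>J$ and $m=m_j$. Suppose that numbers $b_P\in|P|^{-5}\Z[\zeta]$ have been chosen for $\deg P<j$, and that \eqref{system} holds in degrees less than $j$. By Fourier inversion on $G_m$, the equations \eqref{system} in degree $j$ are equivalent to
\begin{align}\label{cell}
\sum_{P\in I_j(x)}b_P\ =\ y(x)\ :=\ q^{-m}\sum_{\chi\in\widehat G_m}R_j(\chi)\overline\chi(x)\ -\sum_{\substack{f\in I_j(x)\\ f\text{ reducible}}}a(f)\qquad(x\in G_m).
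\end{align}
The right-hand side is already known.

We check that $y(x)\in q^{-5j}\Z[\zeta]$. By \eqref{Euler}, $a(f)\in|f|^{-5}\Z[\zeta]$ whenever all prime factors of $f$ have degree less than $j$. This deals with the second sum. The terms of the first sum are permuted by $\operatorname{Gal}(\overline\Q/\Q(\zeta))$, by \eqref{W}, so that sum lies in $\Q(\zeta)$. With $i=D-j$, the number $q^{6i}R_j(\chi)$ is an algebraic integer. If it is non-zero, then Lem.~\ref{short} gives
\[
m+6i\le\frac{5j}6+4j+12\le5j,
\]
as required.

Write $q^{5j}y(x)=\sum_{r=1}^{p-1}n_r\zeta^r$ with $n_r\in\Z$. By Lem.~\ref{primes}, $N_j(x)\ge2$. Hence we can write $n_r=\sum_{P\in I_j(x)}n_{r,P}$, in more than one way, with integers $n_{r,P}$ satisfying $|n_{r,P}-n_r/N_j(x)|\le2$. Put
\[
b_P:=q^{-5j}\sum_{r=1}^{p-1}n_{r,P}\,\zeta^r\qquad(P\in I_j(x)).
\]
Then \eqref{cell} holds and $b_P\in|P|^{-5}\Z[\zeta]$. Moreover, every $\sigma\in\operatorname{Gal}(\overline\Q/\Q)$ satisfies
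\begin{align}\label{round}
\Big|\sigma(b_P)-\frac{\sigma(y(x))}{N_j(x)}\Big|\ \le\ 2p\,q^{-5j}.
\end{align}
There are at least two choices in each degree, so we obtain uncountably many solutions $(b_P)$ of \eqref{system}. We fix one of them.

\section{Step 4: Bounding the coefficients}\label{bounds}

Let $\|b\|_{\infty,k}$ be the maximum, and $\|b\|_{2,k}$ the root mean square, of $|b_P|$ over the primes of degree $k$. Put $\beta_\infty:=0$ and $\beta_2:=1/5$.

\begin{prop}\label{size}
For all $k\ge1$ and $r\in\{2,\infty\}$, we have
\begin{align}\label{IH}
\|b\|_{r,k}\ \le\ k^{-4}q^{-\beta_rk}.
\end{align}
The same bounds hold for every Galois conjugate of the sequence $(b_P)$.
\end{prop}

Any $\sigma\in\operatorname{Gal}(\overline\Q/\Q)$ commutes with complex conjugation on cyclotomic numbers. Hence $(\sigma b_P)$ satisfies \eqref{system}--\eqref{round} with $\sigma\Theta$ in place of $\Theta$. We shall use nothing about $W_\chi$ except its absolute value, so it suffices to treat $(b_P)$ itself.

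For $k\le J$, the bounds \eqref{IH} follow from \eqref{start}. Let $j>J$, put $m=m_j$, and assume \eqref{IH} for $k<j$.

\subsection{Step 4.1: Reduction to three sums}

Let $\sum'$ denote a sum over monic polynomials whose prime factors all have degree less than $j$. For such $f$, Lem.~\ref{cubic} gives $|a(f)|\le d_3(f)$, the ternary divisor function. In particular $|a(P^e)|\le(e+1)^2$. We claim that
\begin{align}
\sideset{}{'}\sum_{f\ne1}|a(f)|\,|f|^{-4/5}\ &\le\ \frac1{100},\label{E1}\\
\sideset{}{'}\sum_f(1+\deg f)^6\,|a(f)|^2\,|f|^{-3/5}\ &\ll\ 1.\label{E2}
\end{align}
Both sums are bounded by Euler products, since $1+\deg f$ is submultiplicative. There are at most $q^k/k$ primes of degree $k$. By \eqref{IH} with $r=2$, the primes contribute at most $\sum_{k\ge J}k^{-5}$ to \eqref{E1}. The higher prime powers contribute $O(q^{-3/5})$, with an absolute constant. This gives \eqref{E1} for $q$ and $J$ large. In \eqref{E2}, the primes contribute at most $\sum_k(1+k)^6k^{-9}$, and the higher prime powers contribute $O(\sum_kk^6q^{-k/5})$. This proves the claim.

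Give $G_m$ its uniform probability measure, and put $Y(x):=jq^{m-j}y(x)$. By Lem.~\ref{primes}, we have $|y(x)|/N_j(x)\le2|Y(x)|$, and each interval contains a proportion at most $4q^{-m}$ of the primes of degree $j$. So \eqref{round} gives
\begin{align}\label{bY}
\|b\|_{r,j}\ \le\ 4\|Y\|_r+2p\,q^{-5j}\qquad(r=2,\infty).
\end{align}
We split $Y=Y_0-Y_1-Y_2$ according to \eqref{cell}:
\begin{itemize}
\item $Y_0$ comes from the sum over $\chi$;
\item $Y_1$ comes from the reducible $f$ with a prime factor of degree at least $20j/21$;
\item $Y_2$ comes from the set $\mathcal S$ of $f\in\M_j$ with no such prime factor.
\end{itemize}

\subsection{Step 4.2: The dual sums}

We have $Y_0(x)=jq^{-j}\sum_\chi R_j(\chi)\overline\chi(x)$. Group the characters with $R_j(\chi)\ne0$ by the value of $\kappa$, which determines $i=D-j$. By Lem.~\ref{short}, there are at most $j$ groups, and $\max(q^\kappa,q^i)\le q^{6\kappa/5}$. By \eqref{W}, we have $|R_j(\chi)|^2=q^{j-i}|S_i(\chi)|^2$. Hence \eqref{LS} and \eqref{E2} give
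\[
\sum_{\chi:\ \kappa(\chi)=\kappa}|R_j(\chi)|^2\ \ll\ q^{j-i}\cdot q^{6\kappa/5}\cdot q^{3i/5}\ \ll\ q^{7j/5},
\]
because $6\kappa/5=2(i+j)/5+6/5$. Parseval's identity now yields
\begin{align}\label{Y02}
\|Y_0\|_2\ \ll\ j^{3/2}q^{-3j/10}.
\end{align}
Each group has at most $q^\kappa\ll q^{5j/9}$ members. By the Cauchy--Schwarz inequality,
\begin{align}\label{Y0inf}
\|Y_0\|_\infty\ \ll\ j^2q^{-j+5j/18+7j/10}\ =\ j^2q^{-j/45}.
\end{align}

\subsection{Step 4.3: One large prime factor}

The polynomials in $Y_1$ are uniquely of the form $f=gP$, with $1\le\deg g\le j/21$. Then $a(f)=a(g)b_P$. Put $k:=j-\deg g$. Since $m\le5j/6\le7k/8$, Lem.~\ref{primes} applies to the intervals $I_k(x)$ with $x\in G_m$. It shows that $F_k(x):=\sum_{P\in I_k(x)}|b_P|$ satisfies
\[
\|F_k\|_r\ \le\ \frac{2q^{k-m}}k\,\|b\|_{r,k}\qquad(r=2,\infty),
\]
where we use the Cauchy--Schwarz inequality in each interval when $r=2$. Now $gP\in I_j(x)$ exactly when $P\in I_k(x/g^*)$, and translation on $G_m$ preserves norms. By \eqref{IH} and \eqref{E1},
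\begin{align}\label{Y1}
\|Y_1\|_r\ \le\ j^{-4}q^{-\beta_rj}\cdot2\Big(\frac{21}{20}\Big)^5\sideset{}{'}\sum_{g\ne1}|a(g)|\,|g|^{\beta_r-1}\ \le\ \frac3{100}\,j^{-4}q^{-\beta_rj}.
\end{align}

\subsection{Step 4.4: No large prime factor}

We first take $r=2$. By the Cauchy--Schwarz inequality in each interval,
\[
\|Y_2\|_2^2\ \le\ j^2q^{-j}\sum_{f\in\mathcal S}|a(f)|^2\ =\ j^2q^{-2j/5}\sum_{f\in\mathcal S}|a(f)|^2|f|^{-3/5}.
\]
Suppose that every prime power dividing $f$ has degree at most $20j/21$. Then $f$ is a product of two coprime factors of degree at least $j/21$. Indeed, we may split off one exact prime power divisor of degree at least $j/21$ if there is one, and otherwise collect such divisors until their total degree first reaches $j/21$. By \eqref{E2}, these $f$ contribute $O(j^{-12})$ to the last sum.

Every other $f\in\mathcal S$ is exactly divisible by some $P^e$ of degree greater than $20j/21$, and necessarily $e\ge2$. By \eqref{E2}, these $f$ contribute
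\[
\ll\sum_{n>20j/21}n^5q^{n/2-3n/5}\ \ll\ j^{-12}.
\]
Therefore
\begin{align}\label{Y22}
\|Y_2\|_2\ \ll\ j^{-5}q^{-j/5}.
\end{align}

Now take $r=\infty$. Write $f\in\mathcal S\cap I_j(x)$ as $f_1f_2$, with $f_1$ squarefree, $f_2$ powerful and $(f_1,f_2)=1$.

\smallskip
\noindent\underline{Case 1:} $\deg f_2\le j/42$. Then $\deg f_1\ge41j/42$, and the prime factors of $f_1$ have degree less than $40j/42$. As above, $f_1$ is a product of two factors of degree at least $j/42$. If $a(f_1)\ne0$, all prime factors of $f_1$ have degree at least $J\ge2$. A product of integers that are at least $2$ is at least their sum, so \eqref{IH} gives $|a(f_1)|\le(42/j)^8$. Since $\deg f_2\le j-m$, the interval contains exactly $q^{j-m}/|f_2|$ multiples of $f_2$. The contribution to $Y_2(x)$ is thus
\[
\ll\ j^{-7}\sum_{f_2\text{ powerful}}\frac{d_3(f_2)}{|f_2|}\ \ll\ j^{-7}.
\]

\noindent\underline{Case 2:} $\deg f_2>j/42$. Then $\deg\gcd(f,f')>j/84$. By Lem.~\ref{gcd} and the bound $d_3(f)\ll_\varepsilon q^{\varepsilon j}$, the contribution to $Y_2(x)$ is $O(q^{-j/(200p)})$.

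\smallskip
The two cases give
\begin{align}\label{Y2inf}
\|Y_2\|_\infty\ \ll\ j^{-7}.
\end{align}
Inserting \eqref{Y02}--\eqref{Y2inf} into \eqref{bY}, we obtain
\[
\|b\|_{r,j}\ \le\ \Big(\frac{12}{100}+O(j^{-1})\Big)j^{-4}q^{-\beta_rj}\qquad(r=2,\infty).
\]
The implied constant does not depend on $J$, and $j>J$. For $J$ large, this is \eqref{IH} with $k=j$, and Prop.~\ref{size} follows. \qed

\section{Primes in short intervals: proof of Theorem \ref{PNT}}\label{geometry}

This section does not use Lem.~\ref{primes} or Sects.~\ref{construct}--\ref{bounds}. Put $m:=n-h$ and $I:=\{f:\deg(f-f_0)<h\}$. Since $\Lambda(f)=-\sum_{g\mid f}\mu(g)\deg g$, we have
\begin{align}\label{Ei}
\sum_{f\in I}\Lambda(f)=-\sum_{i=1}^niE_i,\qquad E_i:=\sum_{\substack{g\in\M_i,\ k\in\M_{n-i}\\ gk\in I}}\mu(g).
\end{align}
Each linear $g$ has $q^{h-1}$ multiples in $I$, so $E_1=-q^h$. This is the main term. From now on $i\ge2$.

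\subsection{The sum as a trace}

Let $V\subset\A^i\times\A^{n-i}$ be the variety of monic pairs $(g,k)$ such that $\deg(gk-f_0)<h$. Let $V^\circ$ be the open part on which $g$ is squarefree. Let $\phi:\A^n\to\A^i\times\A^{n-i}$ send $(a_1,\dots,a_n)$ to the pair with roots $a_1,\dots,a_i$ and $a_{i+1},\dots,a_n$. It is the quotient map for $S_i\times S_{n-i}$. The preimage $X:=\phi^{-1}(V)$ is given by
\[
e_1(a)=c_1,\quad\dots,\quad e_m(a)=c_m,
\]
where the $e_r$ are the elementary symmetric polynomials and $c_r\in\F_q$.

Let $\mathrm{sgn}$ be the sign character of $S_i$, extended trivially to $S_{n-i}$. Let $\mathcal F$ be the $\mathrm{sgn}$-part of $\phi_*\overline\Q_\ell$. Its stalk vanishes where $g$ has a repeated root. Elsewhere it is the rank one sheaf of the double cover $\sqrt{\operatorname{disc}g}$, and Frobenius acts by its sign on the roots of $g$, which is $(-1)^i\mu(g)$. As $\phi$ is finite,
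\begin{align}\label{iso}
H^r_c(V^\circ,\mathcal F)=H^r_c(X)^{\mathrm{sgn}}.
\end{align}
The trace formula and Deligne's theorem \cite{De} give
\begin{align}\label{Del}
|E_i|\ \le\ \sum_rq^{r/2}\dim H^r_c(V^\circ,\mathcal F).
\end{align}

\subsection{Vanishing in high degree}

We recall Sawin's argument \cite{Sa21}. Let $\overline X\subset\PP^n$ be defined by $e_r(a)=c_ra_0^r$ for $r\le m$, and let $X_\infty$ be its section by $a_0=0$. Since $e_1,\dots,e_n$ is a regular sequence, these are complete intersections of dimensions $h$ and $h-1$.

We have $\partial e_r/\partial a_l=\sum_{s<r}(-a_l)^se_{r-1-s}$. The Jacobian matrix of $(e_1,\dots,e_m)$ is therefore row equivalent to $(a_l^s)_{0\le s<m}$. So a singular point of $X_\infty$ has fewer than $m$ distinct coordinates. At such a point, put $F(u):=\prod_l(1-a_lu)$. The rational function $F'/F=-\sum_la_l/(1-a_lu)$ has a numerator of degree less than $m$. It vanishes to order at least $m$ at $u=0$, because $F\equiv1\pmod{u^{m+1}}$. Hence $F'=0$.

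Thus $e_r(a)=0$ unless $m<r\le n$ and $p\mid r$, which leaves at most $h/p+1$ indices. The map $a\mapsto(e_r(a))_r$ is finite, so the singular locus of $X_\infty$ has projective dimension at most $h/p$. A singular point of $\overline X$ with $a_0=0$ is singular on $X_\infty$. So the singular locus of $\overline X$ has dimension at most $h/p+1$.

Let $r\ge h+h/p+3$. By Lem.~\ref{HK}, both $H^r(\overline X)$ and $H^{r-1}(X_\infty)$ come from projective space, so $S_n$ acts trivially on them. The character $\mathrm{sgn}$ is non-trivial because $i\ge2$. The exact sequence $H^{r-1}(X_\infty)\to H^r_c(X)\to H^r(\overline X)$ and \eqref{iso} now give
\begin{align}\label{vanish}
H^r_c(V^\circ,\mathcal F)=0\qquad\text{for }r\ge h+h/p+3.
\end{align}

\subsection{A model of bounded degree}

Define the symmetric $i\times i$ Bezoutian matrix $B(g)$ by
\[
\frac{g(s)g'(t)-g(t)g'(s)}{s-t}=\sum_{0\le\lambda,\nu<i}B_{\lambda\nu}(g)\,s^\lambda t^\nu .
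\]
Its entries have degree at most $2$ in the coefficients of $g$. Let $g$ be squarefree, and let $M$ be the Vandermonde matrix of its roots $a_l$. Evaluating at pairs of roots gives $MB(g)M^{\mathsf T}=\operatorname{diag}(g'(a_l)^2)$. Taking determinants, we find that $\det B(g)=\operatorname{disc}g$.

Let $Z$ be the variety of tuples $(g,k,u,v,z)$ with
\[
(g,k)\in V,\qquad \deg u<i-1,\qquad\deg v<i,\qquad ug+vg'=1,\qquad z\in\A^i.
\]
The equation for $(u,v)$ is a square linear system. It is soluble only if $g$ is squarefree, and then its matrix is invertible. Hence $Z\simeq V^\circ\times\A^i$. On the other hand, $Z$ is cut out by at most $3n$ equations of degree at most $2$ in at most $4n$ variables. Put $Q:=z^{\mathsf T}B(g)z$, a polynomial of degree at most $4$.

Fix a non-trivial additive character $\psi$. For an invertible symmetric matrix $B$, diagonalization shows that $H^*_c(\A^i,\mathcal L_{\psi(z^{\mathsf T}Bz)})$ is one-dimensional and lies in degree $i$. Frobenius acts on it by the quadratic character of $\det B$, times a power of a Gauss sum that does not depend on $B$. These lines form a lisse sheaf as $B$ varies, since $\GL_i$ acts transitively on such matrices over $\overline\F_q$. By Chebotarev's theorem, this sheaf is geometrically that of the double cover $\sqrt{\det B}$. Pulling back along $g\mapsto B(g)$, we obtain
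\[
H^{r+i}_c(Z,\mathcal L_{\psi(Q)})\ \simeq\ H^r_c(V^\circ,\mathcal F).
\]
By Lem.~\ref{Betti}, the dimensions of these spaces sum to at most $C_1^{7n}$. Together with \eqref{Del} and \eqref{vanish}, this gives
\[
|E_i|\le C_1^{7n}q^{(h+h/p+3)/2}\qquad(i\ge2).
\]
Thm.~\ref{PNT} follows from \eqref{Ei}. \qed

\section{Back to \textit{L}-functions: end of the proof of Theorem \ref{main}}\label{finish}

\subsection{Step 5: The representation}

By Prop.~\ref{size} and \eqref{start}, every conjugate of every $b_P$ has absolute value less than $1$. Let $\Pi_P$ be the unramified representation with the Euler factor \eqref{Euler}, and put
\[
\Pi:=\pi_\infty\otimes\bigotimes\nolimits_P'\Pi_P .
\]
By Lem.~\ref{cubic}, the central character is trivial, and all conjugates of the Satake parameters lie on the unit circle. Since $|P|^5b_P\in\Z[\zeta]$, we obtain (a). Distinct sequences $(b_P)$ give distinct representations.

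\subsection{Step 6: The functional equations}

The representations $\Pi$ and $\pi$ agree at $\infty$. At every other place, both are unramified with trivial central character. Their twists by $\omega_\chi$ therefore have the same $\epsilon$-factor \eqref{W}. With $T=q^{-s}$, we have
\[
L(s,\Pi\otimes\omega_\chi)=\sum_{j\ge0}S_j(\chi)T^j,\qquad
L(s,\widetilde\Pi\otimes\omega_\chi^{-1})=\sum_{j\ge0}\overline{S_j(\chi)}\,T^j\qquad(\re s>1).
\]
Let $j\ge D/2=3(\kappa-1)/2$. Then $j>J$ and $c(\chi)\le2j/3+1\le m_j$, so \eqref{system} applies. For $j>D$, it shows that $S_j(\chi)=0$. Both $L$-functions are thus polynomials in $q^{-s}$. For $D/2\le j\le D$, it shows that
\begin{align}\label{FE}
S_j(\chi)=W_\chi\,q^{j-D}\,\overline{S_{D-j}(\chi)},
\end{align}
where both sides vanish if $j=D/2$. Since $|W_\chi|^2=q^D$, the identity \eqref{FE} for $j$ is equivalent to the one for $D-j$. It therefore holds for $0\le j\le D$, which is \eqref{nice}. Twisting by $|\cdot|^z$ only shifts $s$, so (b) follows.

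\subsection{Step 7: A zero off the critical line}

By Step 6, we can write $L(s,\Pi)=\prod_{l=1}^{3J-3}(1-\rho_lT)$. Compare the coefficients of $T^J$ in the logarithms of this product and of the Euler product. By \eqref{start} and temperedness,
\[
-\frac1J\sum_l\rho_l^J\ =\ q^{-\lceil J/4\rceil}\,\#\{P:\deg P=J\}+O(q^{J/2}).
\]
For $J$ large, the right-hand side has absolute value $\gg q^{3J/4}/J$, which exceeds $3q^{J/2}$. Hence some $|\rho_l|$ exceeds $q^{1/2}$. This proves (c).

\subsection{Step 8: Failure of automorphy}

Suppose that $\Pi$ is quasi-automorphic. By \cite[Prop.~2]{Lan}, there are cuspidal representations $\tau_1,\dots,\tau_d$ of general linear groups, and a finite set of places $\Sigma\ni\infty$, such that for $P\notin\Sigma$ the Satake parameters of $\Pi_P$ are those of $\tau_{1,P},\dots,\tau_{d,P}$ taken together. These parameters have absolute value $1$, so each $\tau_l$ has unitary central character. We have
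\[
L^\Sigma(s,\Pi)=\prod_lL^\Sigma(s,\tau_l).
\]
By the Ramanujan conjecture and the Riemann hypothesis over function fields \cite{La,De}, the right-hand side has no zero with $\re s>1/2$. The left-hand side is $L(s,\Pi)$ times a polynomial in $q^{-s}$, so it has such a zero by (c). This contradiction proves (d), and with it Thm.~\ref{main}. \qed

\section{Proof of Corollary \ref{maincor}}\label{corsec}

Let $\eta$ be the quadratic character attached to $K(\sqrt t)$, and let $\Pi$ be as in Thm.~\ref{main}. At each place, induce unitarily from $\Pi_v$ and $n-3$ copies of $\eta_v$. This gives an irreducible representation $\Pi_n$ of $\GL_n(\A_K)$, which is everywhere tempered and has central character $\eta^{n-3}$. We have
\[
L(s,\Pi_n\otimes\omega)=L(s,\Pi\otimes\omega)\,L(s,\eta\omega)^{n-3},
\]
and likewise for the $\epsilon$-factors. If $\omega$ is unramified outside $\infty$, then $\eta\omega$ is ramified at $t$, so $L(s,\eta\omega)$ is a polynomial in $q^{-s}$. Hence (b) and (c) pass from $\Pi$ to $\Pi_n$. Step 8 applies without change and gives (d). \qed

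\end{document}
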